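\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\hS}{\widehat S}
\newcommand{\hL}{\widehat\Lambda}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}

\title{Inhomogeneous Differential Forms and\\ Global Lagrangian Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

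\begin{document}
\maketitle

\begin{abstract}
We prove a global Darboux theorem. Every projective $(-1)$-shifted
symplectic derived scheme over $\CC$ is the derived intersection of two
smooth Lagrangian subvarieties of a smooth quasi-projective symplectic
variety, one of the two being a projective space. In particular this holds
for the Donaldson--Thomas moduli spaces of a Calabi--Yau threefold. The
second Lagrangian is obtained from the fibrewise Legendre transformation of
the shifted symplectic form.
\end{abstract}

\section{Introduction}

Let $Y$ and $\Lambda$ be smooth Lagrangian subvarieties of a smooth
symplectic variety $S$. By a theorem of Pantev, To\"en, Vaqui\'e and
Vezzosi~\cite{PTVV}, the derived fibre product
\begin{equation}\label{eq.square}
\begin{CD} X @>>> \Lambda\\ @VVV @VVV\\ Y @>>> S \end{CD}
\end{equation}
carries a $(-1)$-shifted symplectic form. When $Y$ is the zero section of
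$S=T^*Y$ and $\Lambda$ is the graph of $df$, one gets the derived critical
locus of $f$.

Moduli spaces of sheaves on a Calabi--Yau threefold carry the same
structure~\cite{PTVV}, although their definition involves no symplectic
variety. Behrend and Fantechi~\cite{BF} studied Lagrangian intersections as
a model for these spaces, and some tools, such as deformation quantization
modules~\cite{GS}, require an actual diagram~\eqref{eq.square}. Does such a
diagram always exist?

Locally it does. By the Darboux theorem of Brav, Bussi and Joyce~\cite{BBJ}
and of Bouaziz and Grojnowski~\cite{BG}, a $(-1)$-shifted symplectic derived
scheme is covered by derived critical loci. (For moduli of sheaves, local
analytic charts go back to Joyce and Song~\cite{JS}. For the shift $-2$
there are local presentations as intersections of derived
Lagrangians~\cite{AS} and global constructions in the $C^\infty$
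category~\cite{BKSY}.) To our knowledge the global question has remained
open.

We answer it for all projective $X$. There are three steps. First we embed
$X$ in $Y=\PP^N$ and construct a smooth formal Lagrangian in $T^*Y$ which
meets the zero section in $X$ and induces the given form
(Theorem~\ref{thm.formal}). Next we see on an example that a single critical
locus would not suffice. Finally we replace the formal Lagrangian by an
algebraic one, and obtain~\eqref{eq.square} with $S$ quasi-projective
(Theorem~\ref{thm.main}).

The method comes from Khudaverdian and Voronov~\cite{KV}. They regard an
inhomogeneous closed form as a function on the odd tangent bundle and invert
it by the fibrewise Legendre transformation, so that the linear equation
$d\omega=0$ becomes a quadratic Maurer--Cartan equation. They also note that
a linear term in the form produces a vector field. A shifted symplectic form
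is an inhomogeneous form, $\omega=\omega_2+\omega_3+\dots$, and
Pridham~\cite{Pr} developed the corresponding passage to shifted Poisson
structures. We take for the linear term the Liouville form of $T^*Y$. The
resulting vector field deforms the equations of $X$ into the equations
of~$\Lambda$.

Our conventions are as follows. The ground field is $\CC$, and varieties may
be disconnected. A derived scheme is \emph{projective} if it admits a closed
embedding in a projective space. For quasi-smooth $X$ this means that the
classical truncation is proper and that some line bundle on $X$ is ample on
it. The groups $H^i(X,-)$ are hypercohomology groups on the derived scheme.
The \emph{degree} of a form is its total degree, which includes the number
of differentials, and all signs and commutators refer to it. We write $F^2$
for the forms containing at least two differentials. Repeated coordinate
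indices are summed.

\section{Main constructions}

Let $(X,\omega)$ be a projective $(-1)$-shifted symplectic derived scheme.
Since $\TT_X\simeq\LL_X[-1]$, it is quasi-smooth of virtual dimension zero.
In particular $\cO_X$ has finitely many non-zero cohomology sheaves. By
Serre's theorems, after a Veronese map we have a closed embedding
$X\subset Y=\PP^N$, $N\geq1$, such that for all $m\geq 1$
\begin{equation}\label{eq.normal}
H^{i}(X,\cO_X(m))=0 \ \text{ for } i>0,\qquad
H^0(Y,\cO_Y(m))\to H^0(X,\cO_X(m))\ \text{ is onto.}
\end{equation}
Denote by $T$ the tangent bundle of $Y$ and by $S^kT$ its symmetric powers.
The Euler sequence gives a left resolution of $S^kT$ by sums of $\cO(k)$ and
$\cO(k-1)$. Hence $T\otimes S^kT$ has one by sums of $\cO(k+1)$, $\cO(k)$
and $\cO(k-1)$. From~\eqref{eq.normal} we get
\begin{equation}\label{eq.vanish}
H^1(X,S^2T)=0,\qquad H^1(X,T\otimes S^kT)=0\quad\text{for } k\geq2 .
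\end{equation}

We need a model of $X$ on which $\omega$ is a single differential form. Take
a homogeneous Tate resolution of
$\CC\oplus\bigoplus_{m\geq1}R\Gamma(X,\cO_X(m))$ over the homogeneous
coordinate ring of $Y$. It gives a sheaf of differential graded algebras
\[
\cA=\Sym_{\cO_Y}E\simeq\cO_X ,\qquad E=E^{-1}\oplus E^{-2}\oplus\cdots ,
\]
where $E^{-j}$ is a vector bundle placed in degree $-j$.

Let $\cC$ be the Thom--Whitney resolution of $\cO_Y$ for the standard cover
$U_0,\dots,U_N$, see~\cite{NA}. Its sections over $V$ are the families of
polynomial forms on the simplices $\Delta^I$ with coefficients in
$\cO(V\cap U_I)$, compatible with restriction to faces. It is a bounded
commutative differential graded algebra of flat quasi-coherent sheaves, and
derivatives along $Y$ act on it. For every quasi-coherent $\mathcal M$, the
complex $\cC\otimes\mathcal M$ is a resolution of $\mathcal M$ by sheaves
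without higher cohomology. Over $U_a$, evaluation at the vertex $a$ is a
quasi-isomorphism of algebras $\cC\to\cO_Y$ commuting with derivatives.

From now on $S=T^*Y$, with local coordinates $x^i,p_i$ and Liouville form
$\theta=p_i\,dx^i$. Let $\hS$ be the completion of $S$ along $Y$. Put
\[
A=\cC\otimes\cA,\qquad B=\prod_{k\geq0}A\otimes S^kT ,
\]
and denote their differential by $Q$. Let $\Omega(A)$ and $\Omega(B)$ be the
de Rham algebras of $\cA$ and $\cA\otimes\Sym T$ over $\CC$, tensored with
$\cC$ over $\cO_Y$. We complete them with respect to the number of
differentials and to the \emph{weight}, which counts the factors $p_i$ and
$dp_i$. The de Rham differential $d$ anticommutes with $Q$, and we set
$D=d+Q$. The symplectic structure is represented by a global section of
degree~$1$,
\[
\omega=\omega_2+\omega_3+\dots\in\Gamma(Y,F^2\Omega(A)),\qquad D\omega=0,
\]
where $\omega_r$ contains $r$ differentials. In particular $Q\omega_2=0$.
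For the other forms and fields in this section a numerical subscript denotes
the weight.

Call a derivation $u$ of $B$ a \emph{vertical field} if it is continuous and
kills $\cC\otimes\Sym T$. It defines a derivation $\iota_u$ of $\Omega(B)$
by $\iota_ub=0$ and $\iota_u\,db=u(b)$ for $b\in B$. Put $L_u=[\iota_u,d]$.
Evaluation on $b$ and $db$ shows that contractions commute with one another,
that $[Q,\iota_u]=\iota_{[Q,u]}$, and that $[\iota_v,L_v]=-\iota_{[v,v]}$ if
$v$ has degree~$1$.

Take a global vertical field $v=v_1+v_2+\cdots$ of degree $1$ and a global
form $\beta=\beta_1+\beta_2+\cdots$ of degree $0$. Define
\begin{equation}\label{eq.psi}
\Psi=e^{\iota_v}(\omega+D\beta+\theta),\qquad
\kappa=(Q+v)^2=[Q,v]+\tfrac12[v,v].
\end{equation}
The exponential is a finite sum in each weight, and $\Psi_0=\omega$. If
forms are viewed as functions of coordinates $z$ and their differentials,
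$e^{\iota_v}$ is the translation $dz\mapsto dz+v(z)$.

\begin{prop}\label{prop.bianchi}
For any $v$ and $\beta$,
\begin{equation}\label{eq.bianchi}
(D+L_v)\Psi=d\theta+\iota_\kappa\Psi ,\qquad [Q+v,\kappa]=0 .
\end{equation}
\end{prop}

\begin{proof}
By the commutation relations above,
\[
e^{\iota_v}De^{-\iota_v}=D+[\iota_v,D]+\tfrac12[\iota_v,[\iota_v,D]]
=D+L_v-\iota_\kappa .
\]
Apply this to $\Psi$. We have $D(\omega+D\beta+\theta)=d\theta$, and
$\iota_v\,d\theta=0$ because $v$ is vertical. The second identity says that
$Q+v$ commutes with its square.
\end{proof}

(The conjugation formula is familiar from the theory of period maps,
see~\cite{FM}. The first identity in~\eqref{eq.bianchi} plays the role of
the formula in~\cite{KV} that expresses $d\omega$ through the Schouten
square of the Legendre transform.)

\begin{de}
We call $(v,\beta)$ a \emph{Legendre pair} if $\kappa=0$ and $\Psi\in F^2$.
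\end{de}

To explain the name, put $\omega'=\omega+D\beta$ and write
$\theta=\theta_a\,dz^a$. The condition $\Psi\in F^2$ says that $v$ is a
fibrewise critical point of $\omega'+\theta$ with critical value zero:
\[
\frac{\p\omega'}{\p(dz^a)}\Big|_{dz=v}=-\theta_a,\qquad
(\omega'+\theta)\big|_{dz=v}=0 .
\]
So the Legendre map of $\omega'$ sends $v$ to $-\theta$, and the Legendre
transform vanishes there. In~\cite{KV} this map is invertible and such an
equation is solved by iteration. Here $\omega$ is non-degenerate only up to
homotopy and $v$ has to be vertical. Can the iteration still be carried out?

\begin{thm}\label{thm.pair}
For an embedding satisfying~\eqref{eq.normal}, there is a Legendre pair in
which $\beta_1$ is a $1$-form not containing $dp$.
\end{thm}

\begin{proof}
\emph{The linearized equations.} For $k\geq1$ consider three complexes of
global sections.
\begin{itemize}
\item The complex $\mathfrak g_k=\Hom_{\cO_Y}(E,A\otimes S^kT)$ of vertical
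fields of weight $k$, with differential $[Q,\ ]$. It computes
$R\Gamma(X,\TT_{X/Y}\otimes S^kT)$.
\item The weight $k$ part $\mathfrak f_k$ of $\Gamma(Y,\Omega(B)/F^2)$, with
differential $D$.
\item Its subcomplex $\mathfrak h_k=\Gamma(Y,\Omega^1(A)\otimes S^kT)$ of
$1$-forms without $dp$. It computes $R\Gamma(X,\LL_X[-1]\otimes S^kT)$.
\end{itemize}
The map $u\mapsto\iota_u\omega_2$ is a chain map
$\mathfrak g_k\to\mathfrak h_k\subset\mathfrak f_k$. Let $K'_k\subset K_k$
be the two cones. Thus
\[
K_k^n=\mathfrak g_k^{n+1}\oplus\mathfrak f_k^n,\qquad
\delta(u,\gamma)=\bigl([Q,u],\ D\gamma+(-1)^n\iota_u\omega_2\bigr).
\]
The form $\omega_2$ identifies $\LL_X[-1]$ with $\TT_X$, and the cone of
$\TT_{X/Y}\to\TT_X$ is $T|_X$. Therefore
\[
H^n(K'_k)=H^n(X,T\otimes S^kT).
\]

The $1$-forms $dp_i\,c^i$ of weight $k$ along the fibres of $S\to Y$ make up
the bundle $T\otimes S^{k-1}T$. The fibrewise exact ones make up its direct
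summand $S^kT$. Let $W_k$ be the quotient. Keeping only the $dp$-part of the
$1$-form component gives a surjective chain map
$\rho\colon K_k\to\Gamma(Y,A\otimes W_k)[-1]$. Its kernel contains $K'_k$,
and $\ker\rho/K'_k$ is, up to shift, the cone of the identity of
$\Gamma(Y,A\otimes S^kT)$. Hence there is an exact sequence
\begin{equation}\label{eq.exact}
H^1(X,T\otimes S^kT)\longrightarrow H^1(K_k)
\overset{\rho}{\longrightarrow}H^0(X,W_k).
\end{equation}

\emph{Weight one.} We look for $v_1\in\mathfrak g_1$ and
$\beta_1\in\mathfrak h_1$ with
\begin{equation}\label{eq.one}
[Q,v_1]=0,\qquad Q\beta_1+\iota_{v_1}\omega_2+\theta=0 .
\end{equation}
The obstruction is the class of $(0,\theta)$ in
$H^1(K_1')=H^1(X,T\otimes T)$. It is the composite
\[
T^*|_X\to\LL_X\simeq\TT_X[1]\to T|_X[1],
\]
that is, the image of the tensor inverse to $\omega_2$. The inverse of a
skew-symmetric form of odd degree is a symmetric tensor, as is usual for an
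odd symplectic structure. So the obstruction lies in the summand
$H^1(X,S^2T)$, which is zero by~\eqref{eq.vanish}.

\emph{Higher weights.} Let $k\geq1$. Suppose that $v_1,\dots,v_k$ and
$\beta_1,\dots,\beta_k$ have been chosen, with $\beta_1\in\mathfrak h_1$, so
that $\kappa$ and $\Psi\bmod F^2$ vanish in weights $\leq k$. Set the other
components to zero for the moment. The operator $L_v$ preserves $F^2$, and
$d\theta\in F^2$. Hence the weight $k+1$ part of~\eqref{eq.bianchi} gives
\[
[Q,\kappa_{k+1}]=0,\qquad
D\Psi_{k+1}\equiv\iota_{\kappa_{k+1}}\omega_2 \mod F^2 .
\]
In other words, $o=(\kappa_{k+1},\Psi_{k+1}\bmod F^2)$ is a $1$-cocycle of
$K_{k+1}$. Introducing $v_{k+1}$ and $\beta_{k+1}$ adds
$\delta(v_{k+1},\beta_{k+1})$ to $o$. So we can continue if $[o]=0$. By
\eqref{eq.vanish} and~\eqref{eq.exact} it is enough to have $\rho[o]=0$. We
shall achieve this by correcting $v_k$ and $\beta_k$.

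The projection $T\otimes S^kT\to W_{k+1}$ splits. Therefore $\rho[o]$ is
represented by $dp_i\,a^i$ for a cocycle
$a\in\Gamma(Y,A\otimes T\otimes S^kT)$ of degree zero. Extend the map
$dx^i\mapsto a^i$ to an $A$-linear map $\Omega^1(A)\to A\otimes S^kT$. This
is possible because $\Omega^1(A)/(A\otimes\Omega^1_Y)$ is free on the vector
bundles $E^{-j}$, and the sheaves $\cC\otimes\mathcal M$ have no $H^1$. Let
$\iota_w$ be the resulting contraction of $\Omega(A)\otimes\Sym T$. It has
degree $-1$ and weight $k$. Since $Qa=0$, the contraction $[Q,\iota_w]$
kills $dx^i$. So it equals $\iota_u$ for a vertical field $u$ of degree $1$.
Put $\gamma=-\iota_w\omega_2\in\mathfrak h_k$. Then $\delta(u,\gamma)=0$.
Consequently the replacement of $(v_k,\beta_k)$ by $(v_k+u,\beta_k+\gamma)$
preserves the equations in weights $\leq k$.

Let us find its effect on $\rho(o)$. Write $\p^i=\p/\p p_i$. The form
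$\Psi_{k+1}$ changes by
\[
\iota_u(\theta+D\beta_1)+\iota_{v_1}D\gamma+\iota_u\iota_{v_1}\omega ,
\]
and, if $k=1$, also by $\iota_uD\gamma+\frac12\iota_u^2\omega$. The
differentials $dp_i$ enter only through $d\beta_1$ and $d\gamma$. Hence
$\rho(o)$ changes by $dp_i\,c^i$, where
\[
c^i=\iota_u\p^i\beta_1+\iota_{v_1}\p^i\gamma ,
\]
with the extra term $\iota_u\p^i\gamma$ if $k=1$. By~\eqref{eq.one},
$Q\p^i\beta_1=-dx^i-\iota_{\p^iv_1}\omega_2$. Using
$\iota_u=Q\iota_w+\iota_wQ$ we obtain
\begin{align*}
\iota_u\p^i\beta_1+\iota_{v_1}\p^i\gamma
 &=-a^i+Q(\iota_w\p^i\beta_1)-\p^i(\iota_w\iota_{v_1}\omega_2),\\
2\,\iota_u\p^i\gamma
 &=-Q(\iota_w\iota_{\p^iw}\,\omega_2)-\p^i(\iota_u\iota_w\omega_2).
\end{align*}
All terms are globally defined, since $\p^i$ is tensorial. The terms
$Q(\dots)$ give coboundaries, and the terms $\p^i(\dots)$ give zero in
$W_{k+1}$. So $\rho[o]$ changes by $-[dp_i\,a^i]$ and becomes zero.

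Each component is corrected only once, so the process converges.
\end{proof}

We now pass from a Legendre pair to geometry.

\begin{thm}\label{thm.formal}
There is a smooth closed formal subscheme $\hL\subset\hS$, Lagrangian for
$d\theta$, whose derived intersection with $Y$ is $X$. It induces the form
$\omega$ in the following sense. Let $S'$ be a smooth symplectic variety
with smooth closed Lagrangians $Y$ and $\Lambda$. If the completion of
$(S',Y,\Lambda)$ along $Y$ is symplectomorphic to $(\hS,Y,\hL)$, then
$\Lambda\times_{S'}Y$ with the form of~\cite{PTVV} is equivalent to
$(X,\omega)$.
\end{thm}

\begin{proof}
Take the pair given by Theorem~\ref{thm.pair}. Equip $B$ with the
differential $Q+v$ and $\Omega(B)$ with $D+L_v$. Outside $X$ the algebra $B$
is acyclic, as one sees from the weight filtration.

Near a closed point $x\in X\cap U_a$, replace $\cC$ by $\cO_Y$ by evaluating
at the vertex $a$. Choose $\xi_1,\dots,\xi_N\in\cA^{-1}$ giving a basis of
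the conormal space $H^{-1}(\LL_{X/Y}|_x)$, and put $g_l=Q\xi_l$. As $X$ is
quasi-smooth, the inclusion of the Koszul algebra $\cO_Y[\xi]$ in $\cA$ is a
quasi-isomorphism near $x$. The elements
\[
G_l=(Q+v)\xi_l=g_l+b_l^i\,p_i+\cdots
\]
have degree zero, so they lie in $\cO_{\hS}$. By the weight filtration, $B$
is quasi-isomorphic near $x$ to the Koszul algebra of $G_1,\dots,G_N$ over
$\cO_{\hS}$. The same holds for their modules of $r$-forms, for every $r$.

The space $H^1(\TT_X|_x)$ is the cokernel of $dg\colon T_xY\to\CC^N$, and
the class of $\p^iv_1$ in it is that of the vector $b^i$. By~\eqref{eq.one},
the isomorphism $H^1(\TT_X|_x)\to H^0(\LL_X|_x)$ given by $\omega_2$ sends
this class to $-dx^i$. The $dx^i$ span the target, so the $b^i$ span the
cokernel. Thus $dG_1,\dots,dG_N$ are linearly independent at $x$.

It follows that $B$ is a resolution of the structure sheaf of a smooth
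closed formal subscheme $\hL$ of dimension $N$. Moreover $\Omega^r(B)$ is a
resolution of $\Omega^r_{\hL}$, and
$B\otimes^{L}_{\cO_{\hS}}\cO_Y\to A$ is an equivalence.
Proposition~\ref{prop.bianchi} now reads
\begin{equation}\label{eq.lag}
(D+L_v)\Psi=d\theta,\qquad \Psi\in F^2,\qquad \Psi|_{p=dp=0}=\omega .
\end{equation}
So $d\theta$ is a coboundary in $\Omega^{\geq2}_{\hL}$, which means that it
vanishes on $\hL$.

For the last assertion recall the construction of the shifted form. The
symplectic form of $S'$ lifts to a class in $H^2$ of the homotopy fibre of
\[
F^2\DR(S')\to F^2\DR(\Lambda)\oplus F^2\DR(Y).
\]
The square~\eqref{eq.square} maps this fibre to
$F^2\DR(\Lambda\times_{S'}Y)[-1]$, and the shifted form is the image of the
lifted class. (The order of the two Lagrangians fixes its sign.)

By completion, the square of structure sheaves maps to the square formed by
$\cO_{\hS}$, $B$, $\cO_Y$ and $A$, and the map is an equivalence in the last
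corner. The de Rham algebra is the free graded mixed algebra on the algebra
of functions~\cite[\S1.3]{CPTVV}. So this map extends to a map into the
square formed by $\Omega_{\hS}$, $\Omega(B)$, $\Omega_Y$ and $\Omega(A)$,
and we may compute there. The lift of $d\theta$ is unique, because
$F^2\Omega(B)\simeq\Omega^{\geq2}_{\hL}$ and $\Omega_Y^{\geq2}$ have no
hypercohomology in degree $1$. By~\eqref{eq.lag} it is represented by
$(d\theta,\Psi,0)$, and its image is $\omega$.
\end{proof}

\begin{rem}
Lagrangians in $T^*Y$ are related to symplectic fibrations over $Y$ in the
work of Park~\cite{Pa}, and formal thickenings are built from shifted
Poisson structures by Tomi\'c~\cite{To}. In the latter the given space
becomes a Lagrangian in a formal derived stack. In Theorem~\ref{thm.formal}
it becomes an intersection, and the three other corners
of~\eqref{eq.square} are smooth and classical. This is what requires the
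positivity~\eqref{eq.vanish}.
\end{rem}

\section{Examples}

\begin{ex}
We begin with the local case, for comparison. Let $Y$ be an affine space, so
that $\cC$ is not needed, and let
\[
\cA=\cO_Y[\xi],\qquad Q\xi_i=\p f/\p x^i,\qquad \omega=d\xi_i\,dx^i .
\]
The critical point of $\omega+\theta=(d\xi_i+p_i)\,dx^i$ is given by
$v(\xi_i)=-p_i$. With $\beta=0$ this is a Legendre pair, and $\Psi=\omega$.
The equations $G_i=\p f/\p x^i-p_i=0$ define the graph of $df$.
\end{ex}

\begin{ex}\label{ex.line}
Let $Y=\PP^2$ and $f=xy^2$ on the chart $[x:y:1]$. Let $\Lambda$ be the
closure in $T^*\PP^2$ of the graph of $df$. On the chart $[1:s:t]$ we have
$f=s^2/t^3$, and $\Lambda$ is given by
\[
s=\tfrac12\,t^3p_s,\qquad p_t=-\tfrac34\,t^2p_s^2 .
\]
Although $f$ has a pole here, its Legendre transform $\frac14t^3p_s^2$ in
the variable $s$ is regular, and $\Lambda$ is smooth. On the chart $[s:1:t]$
the graph satisfies $t^3p_s=1$, so no points are added. Thus $\Lambda$ is a
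smooth Lagrangian. The truncation $X_0$ of $X=\Lambda\cap Y$ is a line $C$
with one embedded point, near which its equations are $y^2=xy=0$.

The scheme $X_0$ is not the critical locus of a function on any smooth
variety or complex manifold $U$. Otherwise $\Omega^1_{X_0}|_C$ would be the
cokernel of the Hessian. The Hessian would induce a generically invertible
map $\mathcal N\to\mathcal N^*$, where $\mathcal N$ is the normal bundle of
$C$ in $U$. The torsion of $\Omega^1_{X_0}|_C$ would be the cokernel of this
map, of even length $-2\deg\mathcal N$. But this torsion is
$\CC[x]/(x)\,dy$, of length one. (This is the orientability obstruction of
Joyce~\cite{Jo}.) So Lagrangian intersections cannot be replaced by critical
loci in our theorems.
\end{ex}

\begin{ex}\label{ex.moduli}
Let $V$ be a smooth projective threefold with trivial canonical bundle.
Consider Gieseker stable sheaves on $V$ of rank $r>0$ with fixed Chern
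character and fixed determinant, and assume that there are no strictly
semistable ones. For $r=1$ and trivial determinant these are the ideal
sheaves of curves and points counted by the Donaldson--Thomas invariants.

Their derived moduli stack is open in a fibre of the determinant
map~\cite{STV}, and is a $\mu_r$-gerbe over a derived scheme $X$ with
projective truncation. The tangent complex at a sheaf $\mathcal F$ is the
trace-free part of $R\!\Hom(\mathcal F,\mathcal F)[1]$. The form
of~\cite{PTVV} is non-degenerate on it and descends to $X$. The ample line
bundle supplied by geometric invariant theory is a product of powers of the
determinants $\det R\Gamma(\mathcal F(m))$, see~\cite{HL}. These are defined
on the derived stack, and their $r$-th powers descend to $X$. So $X$ is
projective in our sense.
\end{ex}

\section{Algebraic Lagrangian intersections}

In Example~\ref{ex.line} the Lagrangian was algebraic, while in general we
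have only a formal series. Being Lagrangian is a differential condition, so
Artin approximation does not apply to it directly. We therefore approximate
the subvariety first, ignoring the form. Once the subvariety is fixed, the
condition on the form is linear, and the form can be approximated in its
turn.

Let $Z$ be the cone of nilpotent $(N+1)\times(N+1)$ matrices of rank at most
one. The moment map $S=T^*\PP^N\to Z$ is projective and is an isomorphism
outside $Y$. The ideal $\m$ of the vertex generates the ideal $J$ of $Y$.
Let $R$ be the henselization of $Z$ at the vertex and $\widehat R$ its
completion. Write $S_R$ for the base change of $S$, and $Y_k$ for the
subscheme defined by $J^{k+1}$.

If $\mathcal M$ is a finitely generated graded $\Sym T$-module, then
\begin{equation}\label{eq.serre}
H^1(Y,\mathcal M_j)=0\qquad\text{for } j\gg0 .
\end{equation}
Indeed, the sum of these groups is $H^1$ of a coherent sheaf on $S$. This is
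a coherent module on $Z$ supported at the vertex, so it has finite
dimension.

\begin{prop}\label{prop.sub}
There are a closed subscheme $\Lambda\subset S_R$, locally given by $N$
equations with independent differentials, and an automorphism $g$ of $\hS$,
equal to the identity on $Y_2$, which maps the completion of $\Lambda$ onto
$\hL$.
\end{prop}

(The second half of the proof is a finite determinacy argument in the manner
of Hironaka and Rossi~\cite{HR}.)

\begin{proof}
By Grothendieck's existence theorem, $\hL$ is the completion of a closed
subscheme of $S_{\widehat R}$. This subscheme is locally given by $N$
equations near $Y$, hence everywhere, since $S_{\widehat R}$ is proper over
a local ring. Assign to an $R$-algebra $R'$ the set of closed subschemes of
$S_{R'}$ locally given by $N$ equations. This functor commutes with filtered
colimits. Artin's theorem~\cite[Theorem 1.12]{Ar} says that, for such a
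functor, an element over $\widehat R$ is congruent modulo any given power of
$\m$ to an element over $R$. So for each $k\geq2$ we get
$\Lambda\subset S_R$ with $\Lambda\cap Y_k=\hL\cap Y_k$. The differentials
of its $N$ equations are independent along $X$, hence on all of $\Lambda$ by
properness.

It remains to construct $g$ when $k$ is large. Let $\cI$ and $\cI'$ be the
ideals of $\hL$ and $\Lambda$ in $\cO_{\hS}$, so that
$\cI+J^{k+1}=\cI'+J^{k+1}$. By the Artin--Rees lemma we may assume that
$\cI\cap J^{k+1}\subset J\cI$. For a local section $G$ of $\cI$ choose
$\varepsilon\in J^{k+1}$ with $G+\varepsilon\in\cI'$. In particular we get
elements $G_l+\varepsilon_l$. They generate $\cI'$ near $X$, because their
differentials are independent.

We claim that $\varepsilon$ is unique modulo $\cI+J^{k+2}$. Indeed, suppose
that $\sum c_l(G_l+\varepsilon_l)\in J^{k+1}$. Then
$\sum c_lG_l\in J\cI$. Since the $G_l$ form a basis of $\cI/\cI^2$, we get
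$c_l\in J+\cI$, and the sum lies in $\cI+J^{k+2}$. Thus
$G\mapsto\varepsilon$ is a global section of
$\mathcal N\otimes\gr_J^{k+1}\cO_{\hL}$, where $\mathcal N$ is the normal
bundle of $\hL$.

Apply~\eqref{eq.serre} to the source and to the kernel of the surjection
\[
T_S|_Y\otimes\Sym T\longrightarrow\mathcal N\otimes\gr_J\cO_{\hL} .
\]
It follows that, for $k$ above a bound depending only on $\hL$, our section
lifts, order by order, to a vector field
$\zeta\in\Gamma(\hS,J^{k+1}T_{\hS})$. Then
\[
e^{-\zeta}(G_l+\varepsilon_l)\equiv G_l+e_l \mod J^{k+2},\qquad
e_l\in\cI\cap J^{k+1}\subset J\cI .
\]
The elements $G_l+e_l$ generate $\cI$. So $e^{-\zeta}\cI'$ agrees with $\cI$
modulo $J^{k+2}$. Repeat the argument with $k+1$, and so on. The product of
the automorphisms converges and gives $g$.
\end{proof}

Put $\hat\theta=g^*\theta$. The completion of $\Lambda$ is Lagrangian for
the formal symplectic form $d\hat\theta$.

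\begin{prop}\label{prop.form}
There is a $1$-form $\theta'$ on $S_R$, congruent to $\theta$ modulo $J^2$,
such that $\Lambda$ is Lagrangian for $d\theta'$. It can be chosen so that
$d\theta'$ and $d\hat\theta$ are related by an automorphism of $\hS$ which
fixes $Y$ and preserves the completion of $\Lambda$.
\end{prop}

\begin{proof}
Consider the finitely generated $R$-modules
\[
P=\Gamma(\Lambda,\cO_\Lambda),\qquad M=\Gamma(S_R,\Omega^1),\qquad
M'=\Gamma(\Lambda,\Omega^1_\Lambda).
\]
By the theorem on formal functions, their completions are the corresponding
modules of formal sections. The cokernels of $R\to P$ and $M\to M'$ are
supported at the vertex, so they are killed by some $\m^c$.

We first show that $\hat\theta|_\Lambda=d\hat s$ with
$\hat s\in\widehat P$. The scheme $\Lambda$ comes from a smooth variety over
an \'etale neighbourhood of the vertex. Its holomorphic de Rham complex,
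completed along $X$, is a resolution of the constant
sheaf~\cite[Ch.~IV]{Ha}. So the closed form $\hat\theta|_\Lambda$ has local
primitives in the classical topology. They are locally constant on
$X_{\rm red}$, because $\hat\theta$ vanishes along $Y$. Normalize them to be
zero there. Then they agree on overlaps, and GAGA on the infinitesimal
neighbourhoods of $X$ gives $\hat s$.

Choose $\alpha\in M$ and $s\in P$ congruent to $\hat\theta$ and $\hat s$
modulo $\m^{c+4}$. Then $\alpha|_\Lambda-ds$ lies in $\m^{c+3}M'$, so it is
the restriction of some $\alpha'\in\m^3M$. Put $\theta'=\alpha-\alpha'$. We
have $\theta'|_\Lambda=ds$ and $\theta'\equiv\theta$ modulo $J^2$. Hence
$d\theta'$ vanishes on $\Lambda$. It is non-degenerate along $Y$, and so on
all of $S_R$.

Similarly, $s-\hat s$ is the restriction of some $h\in\m^4\widehat R$. The
form $\eta=\theta'-\hat\theta-dh$ lies in $\m^3\widehat M$ and restricts to
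zero on $\Lambda$. We apply Moser's method to
$\sigma_t=d\hat\theta+t\,d\eta$. Define $\zeta_t$ by
$\iota_{\zeta_t}\sigma_t=-\eta$. This vector field vanishes to third order
along $Y$ and is polynomial in $t$ modulo each power of $J$. It therefore
has a formal flow, which carries $\sigma_0=d\hat\theta$ to
$\sigma_1=d\theta'$. It is tangent to $\Lambda$, because $\Lambda$ is
Lagrangian for $\sigma_t$ and $\eta|_\Lambda=0$.
\end{proof}

We can now state the global Darboux theorem.

\begin{thm}\label{thm.main}
Let $(X,\omega)$ be a projective $(-1)$-shifted symplectic derived scheme
over $\CC$. There are a smooth quasi-projective variety $S'$ with an exact
algebraic symplectic form, smooth closed Lagrangian subvarieties
$Y\cong\PP^N$ and $\Lambda$ of $S'$, and an equivalence of $(-1)$-shifted
symplectic derived schemes
\[
X\simeq\Lambda\times_{S'}Y .
\]
Moreover, $S'$ is an \'etale neighbourhood of the zero section of
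$T^*\PP^N$.
\end{thm}

\begin{proof}
The subscheme $\Lambda$ and the form $\theta'$ are defined on
$S'=S\times_ZZ'$ for an affine \'etale neighbourhood $Z'$ of the vertex,
with a single point over the vertex. The map $S'\to Z'$ is projective. So
after shrinking $Z'$ the form $d\theta'$ is non-degenerate and $\Lambda$ is
smooth and Lagrangian. The zero section is Lagrangian because $\theta'$
vanishes along it. By Propositions~\ref{prop.sub} and~\ref{prop.form}, the
completion of $(S',Y,\Lambda)$ is symplectomorphic to $(\hS,Y,\hL)$. Now
apply Theorem~\ref{thm.formal}.
\end{proof}

Conversely, any such intersection is projective and $(-1)$-shifted
symplectic. So the theorem describes this class of derived schemes exactly.

\begin{coro}
The moduli spaces of Example~\ref{ex.moduli} are intersections of two smooth
Lagrangians in a smooth symplectic variety. Each of them is also the derived
zero locus of a section of a vector bundle on a smooth quasi-projective
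variety.
\end{coro}

For the second statement, restrict to $\Lambda$ the tautological section of
the pull-back of $T^*Y$ to $S'$.

\begin{rem}
In the analytic category one can keep the standard symplectic form. The map
$S'\to T^*\PP^N$ is biholomorphic near $Y$, and $\theta'-\theta$ vanishes to
second order along $Y$. The Moser vector field of the segment joining
$d\theta$ to $d\theta'$ is holomorphic and vanishes on $Y$, so its flow is
defined near $Y$ up to time one. Thus $X$ is cut out of the zero section by
a holomorphic Lagrangian submanifold of a neighbourhood of that section in
$T^*\PP^N$.
\end{rem}

\section{Discussion}

Theorem~\ref{thm.main} makes constructions for Lagrangian intersections
available on compact Donaldson--Thomas moduli spaces. Among them are the
Gerstenhaber and Batalin--Vilkovisky structures of~\cite{BF}, and the
description in~\cite{GS} of the sheaf of vanishing cycles by homomorphisms
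between two deformation quantization modules. The latter needs square roots
of $K_Y$ and $K_\Lambda$. Conditions~\eqref{eq.normal} survive a linear
embedding, so $N$ can be taken odd, and then $K_Y$ has a square root. Since
$\det\LL_X\cong(K_Y\otimes K_\Lambda)|_X$, an orientation of $X$ then gives
a square root of $K_\Lambda$ on an analytic neighbourhood of $X$.

Projectivity was used twice, in~\eqref{eq.vanish} and in the passage to an
algebraic model. We make no claim for non-proper schemes or for moduli
stacks with strictly semistable points. For the stacks it would be natural
to replace $S'$ by a Hamiltonian quotient. We also do not know whether
$\Lambda$ can always be chosen algebraic for the standard form of
$T^*\PP^N$, as it is in Example~\ref{ex.line}.

\end{document}
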